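\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\LCD}{\operatorname{LCD}}
\newcommand{\smin}{s_{\min}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}

\title{Preconditioned hard-edge universality with two moments}
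\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20}

\begin{document}

\begin{abstract}
Fix $d\ge0$. Let $A$ be an $n\times(n+d)$ matrix whose entries are independent copies of a real random variable with mean zero and variance one, and let $G$ be its Gaussian counterpart. We prove
\[
\Prob\bigl(\smin(MA)\le t/\|M^{-1}\|_{\rm HS}\bigr)
=(1+o(1))\,\Prob\bigl(\smin(MG)\le t/\|M^{-1}\|_{\rm HS}\bigr)
\]
uniformly over all deterministic invertible $M$ and all $t\ge e^{-cn}$. Neither symmetry nor any higher moment is assumed. We also find the leading lower-tail coefficient for wide and for tall matrices. This proves both conjectures of H\"aggblom, with their subgaussian hypothesis removed. For $M=I$ it extends the universality theorems of Tao and Vu and of Sah, Sahasrabudhe, and Sawhney to all laws of finite variance. The main ingredient is an isotropic law for the orthogonal complement of $n-k$ random columns, obtained by exposing the columns with large entries first.
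\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The anisotropic hard edge}
How much does the least singular value of a product $MA$, with $M$ fixed and $A$ iid, remember about the law of the entries? H\"aggblom \cite{Hag} showed that its lower tail has a universal leading coefficient when $A$ is square, the entries are symmetric and subgaussian, and the normalized threshold lies between $e^{-cn}$ and $n^{-C}$. We show that the whole distribution above the exponential scale is universal, in the sense of relative error, and that two moments suffice.

Our only assumption on the fixed real random variable $\xi$ is
\begin{equation}\label{eq:entry}
\E\xi=0,\qquad \E\xi^2=1.
\end{equation}
Fix $d\in\Z$ and put $q=|d|+1$. Let $A$ be an $n\times(n+d)$ matrix of independent copies of $\xi$, and let $G$ be the same with standard Gaussian entries. We write $\smin$ for the least of the $\min(n,n+d)$ singular values. For $M\in GL_n(\R)$, set
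\[
h(M)=\|M^{-1}\|_{\rm HS},\qquad B=M^{-1}/h(M),\qquad H=BB^\top,
\]
so that $\Tr H=1$, and define
\[
F^\xi_M(t)=\Prob\bigl(h(M)\smin(MA)\le t\bigr),\qquad
F^G_M(t)=\Prob\bigl(h(M)\smin(MG)\le t\bigr).
\]

\begin{theorem}[Universality at all scales]\label{thm:main}
Assume \eqref{eq:entry} and let $d\ge0$. There is $c>0$, depending only on $d$ and the entry law, such that
\[
\sup_{M\in GL_n(\R)}\ \sup_{t\ge e^{-cn}}
\left|\frac{F^\xi_M(t)}{F^G_M(t)}-1\right|\longrightarrow0
\qquad(n\to\infty).
\]
\end{theorem}

An exponential cutoff cannot be avoided. If $\xi$ has an atom, then two rows of $A$ coincide with probability at least $e^{-Kn}$.

\subsection{Wide and tall coefficients}
Let $g$ be a standard Gaussian vector and $\mathsf G$ a standard Gaussian matrix with $q$ columns. For $H\succeq0$ of any order, put
\[
\Psi_q(H)=\E(g^\top Hg)^{q/2},\qquad
\Phi_q(H)=\E\det(\mathsf G^\top H\mathsf G)^{1/2}.
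\]
Both depend only on the nonzero eigenvalues of $H$, and $\Psi_1=\Phi_1$. When $\Tr H=1$, concavity of the square root and Jensen's inequality give $\Psi_q(H)\ge(2/\pi)^{q/2}$.

\begin{theorem}[Lower-tail coefficients]\label{thm:coeff}
Assume \eqref{eq:entry} and let $d\in\Z$. Put $\Theta=\Psi_q$ if $d\ge0$, and $\Theta=\Phi_q$ if $d<0$. There is $c>0$, depending only on $d$ and the entry law, such that for every sequence $t_n^*\to0$,
\[
\sup_{M\in GL_n(\R)}\ \sup_{e^{-cn}\le t\le t_n^*}
\left|\frac{F^\xi_M(t)}{t^q}-\frac{\Theta(H)}{q!}\right|\longrightarrow0.
\]
\end{theorem}

By polar decomposition, $\Psi_q$ and $\Phi_q$ agree with the Haar averages $\Psi_{n,q}$ and $\Phi_{n,q}$ of \cite{Hag} up to factors $1+O(1/n)$. Thus the case $d=0$ contains the relative asymptotic in the main theorem of \cite{Hag}. Theorem~\ref{thm:main} proves the first conjecture of \cite[Section~10]{Hag}, posed there for subgaussian entries and bounded $t$. The case $d\le0$ of Theorem~\ref{thm:coeff} proves the second, the intrinsic-volume conjecture, posed for symmetric subgaussian entries and $t\le n^{-C}$.

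\begin{corollary}[No preconditioner]\label{cor:identity}
Assume \eqref{eq:entry} and let $d=0$. Uniformly in $t\ge0$,
\[
\Prob\bigl(\sqrt n\,\smin(A)\le t\bigr)=(1+o(1))\bigl(1-e^{-t-t^2/2}\bigr)+O(e^{-cn}).
\]
\end{corollary}

\begin{proof}
For $t$ bounded below, combine Theorem~\ref{thm:main} with Edelman's Gaussian limit \cite{Ede}. For $e^{-cn}\le t=o(1)$, use Theorem~\ref{thm:coeff} and $\Psi_1(I/n)\to1$. For smaller $t$, use monotonicity.
\end{proof}

\subsection{Related work}
For $M=I$, Tao and Vu \cite{TV} proved universality at fixed thresholds under a high moment assumption, and Wang \cite{Wang} obtained quantitative refinements. Sah, Sahasrabudhe, and Sawhney \cite{SSS} reached exponentially small thresholds, with relative error $o(1)$, for square subgaussian matrices. For random signs, He and Cheng \cite{HC} recently proved the Spielman--Teng bound $t+e^{-cn}$, and Gong \cite{Gong} obtained it with the optimal exponential rate. Those two results are sharper than ours for that ensemble when $M=I$.

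Under \eqref{eq:entry} alone, Rebrova and Tikhomirov \cite{RT} proved the upper bound $Kt+e^{-cn}$, extending Rudelson and Vershynin \cite{RV08}. See \cite{Liv,LTV} for inhomogeneous and rectangular versions, and \cite{FP} for intermediate singular values. These estimates leave the constants undetermined. We know of no earlier proof of Corollary~\ref{cor:identity} under \eqref{eq:entry}, even for fixed $t$. For general $M$, Letwin and Polavarapu \cite{LP} identified the scale $h(M)^{-1}$ under a fourth moment assumption. The closest result to ours is \cite{Hag}, where symmetry enters through an average over signed permutations.

\subsection{Proof strategy}
We split $A=[C\ X]$, where $C$ has $n-k$ columns and $k$ is a large constant, and project $X$ onto the normal space $\ker C^\top$. Reduction to a small projected matrix is the idea of \cite{TV}. The preconditioner then acts through the projection $P$ onto that space.

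The first ingredient, Theorem~\ref{thm:iso}, states that $|Pb|^2\approx k/n$ for every deterministic unit vector $b$. It replaces the sign averaging of \cite{Hag} and the coordinate estimates of \cite{NV}, and it covers $b=(1,\dots,1)/\sqrt n$, about which permutations give no information. Isotropic laws are usually proved by resolvent methods under strong moment assumptions \cite{BEKYY}. We add the columns one at a time, as in Girko's method of perpendiculars \cite{Gir}. With two moments, this produces a small error at each of about $\log n$ dyadic codimensions, and the sum of these errors need not be small. We therefore reorder the columns, so that those added at small codimension have small entries. The total error is then controlled by $\E\min(|\xi|,|\xi'|)^4$ for independent copies $\xi,\xi'$, which is finite under \eqref{eq:entry}.

The second ingredient, Theorem~\ref{thm:transfer}, replaces $X$ by a Gaussian block inside an event of exponentially small probability. Such a replacement, followed by a change of threshold, was introduced for one row in \cite{SSS}, and \cite{HC} gives a version with smoothed densities. Ours treats a block and needs no tail bounds for $\xi$.

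\step{Organization}
Section~\ref{sec:geometry} contains the block decomposition. Sections~\ref{sec:iso}--\ref{sec:transfer} prove the isotropic law, its consequences for $C$, and the transfer theorem. Section~\ref{sec:proofs} deduces the main results. Sections~\ref{sec:applications} and~\ref{sec:scope} give applications and state what remains open. Appendix~\ref{app:lcd} proves an arithmetic estimate.

\subsection{Conventions}
We write $|\cdot|$ for the Euclidean and Hilbert--Schmidt norms, $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the $L^p$ norm, and $\dagger$ for the Moore--Penrose inverse. The vector of ones is $\1$, and $\varphi(x)=\E e^{ix\xi}$. Positive constants $c,K$ may change from line to line and never depend on $M$ or $t$. The dimension $n$ is always large.

Besides textbook facts, we use three results from the literature.
\begin{enumerate}
\item[(I1)] Under \eqref{eq:entry}, a square matrix $A$ is singular with probability at most $2e^{-cn}$ \cite{RT}.
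\item[(I2)] Under \eqref{eq:entry}, there are $\delta_0,\rho_0,c\in(0,1)$ such that, with probability at least $1-2e^{-cn}$, a square matrix $A$ satisfies $|Ax|>c\sqrt n$ for all \emph{compressible} $x$. These are the unit vectors within distance $\rho_0$ of a unit vector with at most $\delta_0n$ nonzero entries \cite[Lemma~5.3]{Liv}.
\item[(I3)] If $\eta_1,\dots,\eta_N$ are independent and $\Prob(|\eta_i|\le u)\le Lu$ for all $u\ge u_0$, then $\Prob(\sum\eta_i^2\le u^2N)\le(KLu)^N$ for $u\ge u_0$, with $K$ absolute \cite[Lemma~2.2]{RV08}.
\end{enumerate}

\section{The block inverse geometry}\label{sec:geometry}

Fix $k$ with $l=k+d\ge1$. Write $A=[C\ X]$, with $C\in\R^{n\times(n-k)}$ and $X\in\R^{n\times l}$. Let $P$ be the orthogonal projection onto $\ker C^\top$. When $C$ has full rank, choose measurably an $n\times k$ matrix $V$ with orthonormal columns and $P=VV^\top$, and set
\[
Z=V^\top X,\qquad S=nV^\top HV,\qquad
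\Gamma=\frac1n\bigl(I_l+(C^\dagger X)^\top C^\dagger X\bigr).
\]
We write $Z^G,\Gamma^G$ for these matrices when $X$ is replaced by an independent Gaussian block. Then $Z^G$ is standard Gaussian and independent of $(C,\Gamma^G)$.

For $\Gamma\succeq0$ and a subspace $E$, let $\Gamma_E[x]=\min_{w\in E}|\Gamma^{1/2}(x+w)|^2$. For $S,\Gamma\succeq0$ and $Z$ of full rank with $k\le l$, define
\begin{equation}\label{eq:varrho}
\varrho(S,Z,\Gamma)^2=\max_{|y|\le1}\Gamma_{\ker Z}[Z^\dagger S^{1/2}y].
\end{equation}
For $k>l$ put $\varrho(S,Z,\Gamma)=\varrho(\Gamma,Z^\top,S)$, and put $\varrho=\infty$ when $Z$ is rank deficient. If $S$ and $\Gamma$ are invertible, then $\varrho=1/\smin(S^{-1/2}Z\Gamma^{-1/2})$. In all cases $\varrho\le\|S\|^{1/2}\|\Gamma\|^{1/2}/\smin(Z)$. Finally let $\rho=1/\smin(B^{-1}A)$, so that $F^\xi_M(t)=\Prob(\rho\ge1/t)$.

The following extends the one-column identity of \cite{Hag}.

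\begin{proposition}[Block decomposition]\label{prop:block}
If $C$ has full rank, then $\rho$ and $\varrho(S,Z,\Gamma)$ are either both infinite or differ by at most $\|C^\dagger B\|$.
\end{proposition}

\begin{proof}
Since $\rank A=n-k+\rank Z$, we may assume that both have full rank. Then $\rho$ is the supremum of $\min\{|x|:Ax=By\}$ over those $|y|\le1$ for which the system is solvable. For $x=(x',x'')$, the system reads
\[
Zx''=V^\top By,\qquad x'=C^\dagger By-C^\dagger Xx''.
\]
Thus $|x|$ is within $\|C^\dagger B\|$ of $\sqrt n\,|\Gamma^{1/2}x''|$. As $\sqrt n\,V^\top B$ and $S^{1/2}$ map the unit ball onto the same ellipsoid, the corresponding supremum for $\sqrt n\,|\Gamma^{1/2}x''|$ is $1/\smin(S^{-1/2}Z\Gamma^{-1/2})$.
\end{proof}

Limits of $S$ and $\Gamma$ may be singular, so we need a continuity statement.

\begin{lemma}[Generic continuity]\label{lem:cont}
Fix $\Gamma\succeq0$. For almost every subspace $E$ of a given dimension, the map sending $(\Gamma',E')$ to the quadratic form $\Gamma'_{E'}$ is continuous at $(\Gamma,E)$.
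\end{lemma}

\begin{proof}
Almost every $E$ satisfies $E\cap\ker\Gamma=\{0\}$ or $E+\ker\Gamma=\R^l$. In the first case the form is a Schur complement with invertible pivot. In the second case $\Gamma_E=0$, and the form is nonnegative and upper semicontinuous.
\end{proof}

\section{Isotropy of the normal space}\label{sec:iso}

\begin{theorem}[Isotropic law]\label{thm:iso}
Under \eqref{eq:entry}, for every $p\ge1$,
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\ \sup_{|b|=1}\E\Bigl|\frac nk|Pb|^2-1\Bigr|^p=0.
\]
\end{theorem}

Deleting columns increases $P$. Hence the theorem also gives, for every fixed $k$ and $p$,
\begin{equation}\label{eq:iso-moment}
\sup_n\sup_{|b|=1}\E\bigl(n|Pb|^2\bigr)^p<\infty .
\end{equation}
In this section, constants depend only on the entry law unless indicated.

\subsection{Reordering the columns}
Fix $0<\delta\le1/4$. Put $m=\lfloor(1-\delta)n\rfloor$ and $\alpha=\delta/8$. For $k<j\le m$, define
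\[
L_j=\alpha\log(n/j),\qquad
\tau_j=\inf\{x\ge0:\Prob(|\xi|>x)\le L_j/n\}.
\]
Let $\xi_j$ be $\xi$ conditioned on $|\xi|\le\tau_j$. Write $\mu_j$ and $\sigma_j^2$ for its mean and variance, and $\kappa_j$ for the fourth moment of $(\xi_j-\mu_j)/\sigma_j$.

Since $\Prob(|\xi|>\tau_j)\le\log n/n$, we have $\sigma_j\to1$ uniformly in $j$. By Cauchy--Schwarz,
\begin{equation}\label{eq:mean}
n\mu_j^2\le\epsilon_nL_j,\qquad\text{where }\epsilon_n\to0 .
\end{equation}
Call the laws of $\xi$, $\xi_j$ and $(\xi_j-\mu_j)/\sigma_j$ \emph{admissible}. Their squares are uniformly integrable, so there is $x_0>0$ such that every admissible $\eta$ satisfies
\begin{equation}\label{eq:char}
|\E e^{ix\eta}|\le e^{-x^2/4},\qquad |x|\le x_0.
\end{equation}
Moreover, a vector $Y$ of at most $n$ iid admissible entries satisfies
\begin{equation}\label{eq:second}
\E\,Y^\top WY\le2\Tr W+\log n,\qquad 0\preceq W\preceq I.
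\end{equation}

\begin{lemma}[Summable fourth moments]\label{lem:sum}
Let $\pi_j=(1+j^{-1}\log n)/n$. Then $\tau_j^2\pi_j\le K_\delta$, and $\sum_{k<j\le m}\kappa_j\pi_j/j\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Put $T(x)=\Prob(|\xi|\ge x)$, so that $T(x)\le x^{-2}$ and $T(\tau_j)\ge L_j/n$. Then $\tau_j^2\le n/L_j$. The first claim follows because $L_j\ge c_\delta$ always, and $L_j\ge\frac\alpha2\log n$ for $j\le\sqrt n$.

Next, $\kappa_j\le K\E[\xi^4;\,L_j\le nT(|\xi|)]$. For each $y\ge0$,
\[
\sum_{k<j\le m:\,L_j\le y}\frac1j\le2\min(y/\alpha,\log n),\qquad
\sum_{k<j\le\sqrt n:\,L_j\le y}\frac{\log n}{j^2}\le\min(2y/\alpha,\log n).
\]
Also $\pi_j\le2/n$ for $j>\sqrt n$. The sum in the lemma is therefore at most
\[
K_\delta\,\E\bigl[\xi^4\min\bigl(T(|\xi|),n^{-1}\log n\bigr)\bigr].
\]
This tends to zero by dominated convergence, since $\xi^4T(|\xi|)\le\xi^2$.
\end{proof}

Extend the columns of $C$ to an infinite iid sequence $C_1,C_2,\dots$ and scan it from left to right. For $j=k+1,\dots,m$ in turn, accept the next column whose entries are all at most $\tau_j$ in absolute value, and call it $Y_j$. Let $\mathcal F$ be generated by the acceptance times and the columns that are not accepted. Given $\mathcal F$, the $Y_j$ are independent, and $Y_j$ has iid entries distributed as $\xi_j$.

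The waiting times are independent geometric variables with means at most $e^{2L_j}=(n/j)^{\delta/4}$. These means sum to at most $n\int_0^{1-\delta}x^{-\delta/4}dx\le(1-\delta/2)n$, and each is at most $n^{1/16}$. By Rosenthal's inequality, the event $\mathcal S\in\mathcal F$ that all acceptances occur among the columns of $C$ has probability $1-O(n^{-a})$ for every $a$.

On $\mathcal S$, let $D$ consist of the $n-m$ columns of $C$ that were not accepted. For $k\le j\le m$, let $P_j$ project onto the orthogonal complement of $D,Y_m,\dots,Y_{j+1}$. Then $P_k=P$. For any vector $b$,
\begin{equation}\label{eq:step}
|P_{j-1}b|^2=|P_jb|^2(1-\zeta_j),\qquad
\zeta_j=\frac{\ip u{Y_j}^2}{|P_jY_j|^2},\qquad u=\frac{P_jb}{|P_jb|}.
\end{equation}
Here $0/0=0$ in $\zeta_j$, and $u$ is any unit vector in the range of $P_j$ if $P_jb=0$.

\subsection{A priori bounds}
The first estimate is known \cite{RV15,FP}. We include a short proof.

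\begin{lemma}[Quadratic small balls]\label{lem:small}
Let $Y$ have independent admissible entries, let $y_0$ be deterministic, and let $0\preceq W\preceq I$. Then
\[
\Prob\bigl((Y+y_0)^\top W(Y+y_0)\le c\Tr W\bigr)\le Ke^{-c\Tr W}.
\]
\end{lemma}

\begin{proof}
Put $s=x_0/2$, $y=W^{1/2}g$, and $f(x)=\min(|x|,(2-|x|)_+)$. Gaussian integration and \eqref{eq:char} give
\[
\E e^{-s^2(Y+y_0)^\top W(Y+y_0)/2}=\E e^{is\ip y{Y+y_0}}\le\E_g\exp\Bigl(-\frac{s^2}4\sum_if(y_i)^2\Bigr).
\]
The function $(\sum_i f(y_i)^2)^{1/2}$ is $1$-Lipschitz in $g$. Its second moment is at least $c\Tr W$, because $W_{ii}\le1$. By Gaussian concentration the right side is at most $Ke^{-c\Tr W}$. Apply Markov's inequality.
\end{proof}

\begin{lemma}[Coordinates and the constant vector]\label{lem:apriori}
Condition on $\mathcal F$, and suppose that $\mathcal S$ holds and $D$ has full rank. For each $a>0$, with probability at least $1-n^{-a}$, every $j\in[k,m]$ with $\rank P_j=j$ satisfies
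\begin{equation}\label{eq:apriori}
\max_i(P_j)_{ii}\le K_a\frac{j+\log n}n,\qquad
\frac{|P_j\1|^2}n\le K_a\Bigl(\frac{j+\log n}n\Bigr)^c .
\end{equation}
\end{lemma}

\begin{proof}
\step{Removing a row}
Fix $i,j$ and an integer $r\ge j+\log n$. We show that $(P_j)_{ii}\le Kr/n$ outside an event of probability $Ke^{-cr}$. A union bound then gives the first assertion. We may assume $r\le n/20$.

Let $Y=[Y_{j+1}\cdots Y_m]$, which has $N=m-j\ge n/4$ columns. Write $R_D,R_Y$ for the $i$th rows of $D,Y$, and $D',Y'$ for the remaining matrices. If $(P_j)_{ii}\ne0$, then
\[
1/(P_j)_{ii}=1+\min\{|w|^2:D'^\top w=-R_D,\ Y'^\top w=-R_Y\}.
\]
Let $w_0$ be the shortest solution of the first equation, and let $\Pi$ project onto $\ker D'^\top$, so that $\rank\Pi\le m$. Put $\tilde Y=\Pi Y'$ and $\tilde R=R_Y+Y'^\top w_0$. Every solution $w$ has $\tilde Y^\top w=-\tilde R$. Hence, for $\eta>0$,
\begin{equation}\label{eq:leverage}
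1/(P_j)_{ii}\ge\eta^{-2}\tilde R^\top W\tilde R,\qquad W=\eta^2(\tilde Y^\top\tilde Y+\eta^2)^{-1}.
\end{equation}
Take $\eta^2=2000r^2/n$, which is at most $100r$. It suffices to prove $\Prob(\Tr W\le r)\le e^{-r}$. Indeed, $R_Y$ is independent of $Y'$, so Lemma~\ref{lem:small} then applies to \eqref{eq:leverage}.

\step{The trace of $W$}
For a set $J$ of columns, put $W^J=\eta^2\Pi(\tilde Y_{J^c}\tilde Y_{J^c}^\top+\eta^2)^{-1}\Pi$. These matrices increase with $J$ and lie between $0$ and $I$. Interlacing and the Schur complement formula give
\[
\Tr W^J\le\Tr W+j+|J|,\qquad
W_{vv}=\frac{\eta^2}{\eta^2+Y_v'^\top W^{\{v\}}Y'_v}.
\]
Call column $v$ bad if $Y_v'^\top W^{\{v\}}Y'_v>100r$. If fewer than half of the columns are bad, then $\Tr W\ge n\eta^2/(1600r)>r$.

Fix $J$ with $|J|=r$. If $\Tr W\le r$ and all of $J$ is bad, then $\Tr W^J\le3r$ and $Y_v'^\top W^JY'_v>100r$ for all $v\in J$. Condition on the columns outside $J$. By \eqref{eq:second}, Markov's inequality and independence, this event has probability at most $(7/100)^r$. If at least half of the columns are bad, then a uniformly random $J$ is entirely bad with probability at least $4^{-r}$. Therefore $\Prob(\Tr W\le r)\le(28/100)^r\le e^{-r}$.

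\step{The constant vector}
Use \eqref{eq:step} with $b=\1$, conditionally on $P_j$ of rank $j$. By \eqref{eq:char}, $|\ip u{Y_j}|\ge c$ with probability at least $c$. With \eqref{eq:second}, this shows that $\zeta_j\ge c/(j+\log n)$ with probability at least $c$. For $p=\lceil\log n\rceil$ we obtain $\E(1-\zeta_j)^p\le\exp(-cp/(j+\log n))$. Iterating,
\[
\E\bigl[(|P_j\1|^2/n)^p;\ \rank P_j=j\bigr]\le\bigl(K(j+\log n)/n\bigr)^{cp}.
\]
Markov's inequality and a union bound finish the proof.
\end{proof}

\subsection{One projection step}

\begin{lemma}[Drift]\label{lem:drift}
Let $Y$ have iid centered admissible entries of variance one, bounded by $\tau$, with fourth moment $\kappa$. Let $P$ be a deterministic orthogonal projection of rank $j$, let $u$ be a unit vector in its range, and put $\pi=\max_iP_{ii}/j$. If $|Py_0|\le1$, then $\zeta=\ip u{Y+y_0}^2/|P(Y+y_0)|^2$ satisfies
\[
|j\E\zeta-1|+j\E\zeta^2\le K\bigl(j^{-1}+\kappa\pi(1+\tau^2\pi)+|Py_0|\bigr).
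\]
\end{lemma}

\begin{proof}
First let $y_0=0$. Put $\Pi=P/j$, $s=\ip uY$ and $w=Y^\top\Pi Y-1$. Note that $\sum_i\Pi_{ii}^2\le\pi$, that $(\Pi^2)_{ii}=\Pi_{ii}/j$, and that $u_i^2\le j\pi$. We have
\[
j\zeta=s^2-s^2w+j\zeta w^2,\qquad
\E s^2w=\frac2j+(\kappa-3)\sum_iu_i^2\Pi_{ii},\qquad
\E s^4\le3+\kappa j\pi .
\]
Lemma~\ref{lem:small} gives $1+w\ge c$ outside an event of probability $Ke^{-cj}$. Since $\zeta\le1$, it follows that
\[
j\E\zeta w^2\le K\E s^2w^2+K/j,\qquad j\E\zeta^2\le K\E s^4/j+K/j .
\]
It remains to bound $\E s^2w^2$.

We have $(\E sw)^2=(\E Y_1^3)^2(\sum_iu_i\Pi_{ii})^2\le\kappa\pi$. Let $s_i,w_i$ be $s,w$ with $Y_i$ replaced by zero. Put $v_i=\sum_{h\ne i}\Pi_{ih}Y_h$ and $\Delta_i=w-w_i=\Pi_{ii}Y_i^2+2Y_iv_i$. Then
\[
sw-s_iw_i=u_iY_iw_i+u_iY_i\Delta_i+s_i\Delta_i .
\]
Direct expansion gives
\begin{gather*}
\E w_i^2\le K(\kappa\pi+1/j),\qquad
\E Y_i^2\Delta_i^2\le2\kappa\tau^2\pi^2+8\kappa\pi,\\
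\sum_i\E s_i^2\Delta_i^2\le2\kappa\pi+8\sum_i\Bigl(3(\Pi^2)_{ii}+\kappa\sum_hu_h^2\Pi_{ih}^2\Bigr)\le K(\kappa\pi+1/j).
\end{gather*}
The Efron--Stein inequality $\operatorname{Var}(sw)\le\sum_i\E(sw-s_iw_i)^2$ completes the case $y_0=0$.

In general, adding $y_0$ changes $\sqrt\zeta$ by at most $\min(1,2|Py_0|/|PY|)$. By Lemma~\ref{lem:small}, it therefore changes $\sqrt{j\zeta}$ by at most $K(|Py_0|+1/j)$ in $L^4$. The triangle inequality in $L^2$ and $L^4$ gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:iso}}
Fix an integer $p\ge2$, a unit vector $b$, and $a=p+10$. Write $h_j=|P_jb|^2$.

\step{The initial value}
Let $\Pi_i$ project onto the orthogonal complement of the unaccepted columns among $C_1,\dots,C_i$. It is determined by those first $i$ columns. On $\mathcal S$,
\[
1-h_m=\sum_{i\le n-k\ \text{unaccepted}}\frac{\ip{\Pi_{i-1}b}{C_i}^2}{|\Pi_{i-1}C_i|^2}.
\]
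There are $n-m$ terms, and each $\Pi_{i-1}$ has rank at least $n/2$. By Lemma~\ref{lem:small}, all denominators exceed $cn$ outside an event of exponentially small probability. Hence, for every $\lambda>0$,
\[
\E[1-h_m;\mathcal S]\le K\lambda\delta+K\sup_{|u|\le1}\E\bigl[\ip u{C_1}^2;\ip u{C_1}^2>\lambda\bigr]+o(1).
\]
The variables $\ip u{C_1}^2$ are uniformly integrable. To see this, split $\xi$ into a bounded centered part and a centered part of small variance. Thus $\E[h_m;\mathcal S]\ge1-\omega(\delta)-o(1)$, where $\omega(\delta)\to0$ as $\delta\to0$.

\step{Iteration}
Let $\mathcal A_j$ be the event that $\mathcal S$ holds and that $P_m,\dots,P_j$ have ranks $m,\dots,j$ and satisfy \eqref{eq:apriori}. By (I1) and Lemma~\ref{lem:apriori}, $\Prob(\mathcal A_k^c)=O(n^{-a})$. On $\mathcal A_j$, apply Lemma~\ref{lem:drift} to $Y_j/\sigma_j$, with $y_0=(\mu_j/\sigma_j)\1$. By \eqref{eq:mean} and \eqref{eq:apriori},
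\[
|P_jy_0|^2\le\beta_j^2:=K_a\epsilon_n\log(n/j)\Bigl(\frac{j+\log n}n\Bigr)^c,
\qquad \max_j\beta_j+\sum_j\frac{\beta_j}j\longrightarrow0 .
\]
Together with Lemma~\ref{lem:sum}, this gives deterministic $e_j\ge0$ with $\sum_{k<j\le m}e_j\le K/k+o(1)$ such that, on $\mathcal A_j$ and conditionally on $\mathcal F,Y_m,\dots,Y_{j+1}$,
\[
|\E\zeta_j-1/j|+\E\zeta_j^2\le e_j .
\]
Here $K$ does not depend on $\delta$. Since $(1-\zeta)^p\le1-p\zeta+p^2\zeta^2$, the identity \eqref{eq:step} yields
\[
\E[h_k^p;\mathcal A_{k+1}]\le\prod_{k<j\le m}\Bigl(1-\frac pj+2p^2e_j\Bigr)\le\Bigl(\frac km\Bigr)^pe^{K_p/k+o(1)}.
\]
In the other direction, $\E[h_{j-1};\mathcal A_{j-1}]\ge(1-1/j-e_j)\E[h_j;\mathcal A_j]-O(n^{-a})$. Hence, for large $k$,
\[
\E|Pb|^2\ge\frac km\bigl(1-K/k-o(1)\bigr)\bigl(1-\omega(\delta)-o(1)\bigr)-O(n^{1-a}).
\]
Let $n\to\infty$ and then $\delta\to0$. Uniformly in $b$, the variable $\frac nk|Pb|^2$ has mean at least $1-K/k-o(1)$ and $p$th moment at most $e^{K_p/k}+o(1)$. The case $p=2$ gives convergence to one in $L^2$, and interpolation gives it in every $L^p$. \qed

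\section{The regular deleted matrix}\label{sec:regular}

Constants in this section and the next may depend on $k$ and $d$, except in limits where $k\to\infty$. For a vector or matrix $\theta$, put $\cD(\theta)=\sum_i(1-|\varphi(\theta_i)|^2)$, the sum running over all entries. With $\bar\xi=\xi-\xi'$, we have $\cD(\theta)=2\E\sum_i\sin^2(\theta_i\bar\xi/2)$. Thus $\sqrt{\cD}$ is subadditive and $\cD(\theta)\le|\theta|^2$, so
\begin{equation}\label{eq:D}
\prod_i|\varphi(\theta_i+w_i)|\le e^{-\cD(\theta+w)/2}\le e^{|w|^2/2-\cD(\theta)/4}.
\end{equation}

\begin{proposition}[Arithmetic input]\label{prop:lcd}
For fixed $k$ there is $c_1>0$ such that, with probability at least $1-e^{-c_1n}$, the matrix $C$ has full rank and
\begin{equation}\label{eq:lcd}
\cD(\theta)\ge c_1\min(|\theta|^2,n)\qquad\text{for all }\theta\in\ker C^\top,\ |\theta|\le e^{c_1n}.
\end{equation}
\end{proposition}

The proof is in Appendix~\ref{app:lcd}. Splitting the integral at $|\theta|=e^{c_1n}$ shows that \eqref{eq:lcd} implies, for some $c_2>0$ and all $\eps\ge e^{-c_2n}$ and $R\ge0$,
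\begin{equation}\label{eq:fourier}
\int_{\theta\in\R^{k\times l},\ |\theta|\ge R}e^{-\eps^2|\theta|^2/2-\cD(V\theta)/4}\,d\theta\le Ke^{-cR^2}+o(1).
\end{equation}
Let $\phi_\eps$ denote the centered Gaussian density with covariance $\eps^2I$, in any dimension, and put $\phi=\phi_1$.

Let $C^{(j)}$ be $C$ without its $j$th column. Let $P^{(j)}$ project onto $\ker (C^{(j)})^\top$, and put $\delta_j=|P^{(j)}C_j|$. Suppose that $C^{(j)}$ satisfies Proposition~\ref{prop:lcd} for $k+1$. Majorize the indicator of a ball by $K\eps^{k+1}\phi_\eps$ and use Fourier inversion and \eqref{eq:fourier}. For some $c_3>0$ this gives
\begin{equation}\label{eq:dist}
\Prob(\delta_j\le\eps\mid C^{(j)})\le K\eps^{k+1},\qquad \eps\ge e^{-c_3n}.
\end{equation}
Let $\cG$ be the event that $C$ and all $C^{(j)}$ satisfy Proposition~\ref{prop:lcd}, and that all $\delta_j\ge e^{-c_3n}$. It is invariant under column permutations, and $\Prob(\cG^c)\le e^{-cn}$.

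\begin{lemma}[Inverse moments]\label{lem:moments}
Let $2\le p\le k$. For every deterministic $B$ with $n$ rows and $|B|=1$,
\[
\E[\delta_1^{-p};\cG]+\E[|C^\dagger B|^p;\cG]\le K.
\]
\end{lemma}

\begin{proof}
The $j$th row of $C^\dagger$ is $P^{(j)}C_j/\delta_j^2$. By Jensen's inequality and exchangeability, the second term is at most $\E[(\sqrt n\,|P^{(1)}B|)^p\delta_1^{-p};\cG]$. Integrate \eqref{eq:dist} conditionally on $C^{(1)}$, and then use \eqref{eq:iso-moment} with Minkowski's inequality.
\end{proof}

Call a random variable $Y=Y_{n,k,B}$ \emph{negligible} if
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\sup_{B}\E[|Y|^p;\cG]=0\qquad\text{for every }p\ge1.
\]

\begin{lemma}[Large codimension]\label{lem:large}
Put $\Delta=\frac nkB^\top PB-B^\top B$ and $\Lambda=(C^\top C)^{-1}$. Then
\[
\Tr\Delta,\qquad|\Delta|,\qquad\frac kn\Tr\Lambda-1,\qquad\frac kn|\Lambda|
\]
are negligible. Moreover, $\lim_{k}\limsup_n\sup_B\E[|C^\dagger B|^2;\cG]=0$.
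\end{lemma}

\begin{proof}
Let $b_i$ be the columns of $B$. Theorem~\ref{thm:iso} and polarization give $\|\Delta_{ij}\|_p\le\eta|b_i||b_j|$, where $\eta\to0$ in the iterated limit. Minkowski's inequality then handles $\Tr\Delta$ and $|\Delta|$.

By Jensen's inequality and exchangeability, the assertions about $\Lambda$ follow once $k\Lambda_{11}-1$ and $k\Lambda_{12}$ are shown to be negligible. The leading $2\times2$ block of $\Lambda$ is the inverse Gram matrix of the projections of $C_1,C_2$ onto the $(k+2)$-dimensional normal space of the other columns. By \eqref{eq:iso-moment}, the largest diagonal entry of that projection tends to zero in probability. Lindeberg's theorem therefore shows that the block converges in law, as $n\to\infty$, to an inverse Wishart matrix with $k+2$ degrees of freedom. Since $\Lambda_{jj}=\delta_j^{-2}$, Lemma~\ref{lem:moments} gives convergence of moments of order below $k/2$ on $\cG$. As $k\to\infty$, $k$ times this inverse Wishart matrix tends to $I_2$ in every $L^p$.

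Finally, $\E[|C^\dagger B|^2;\cG]\le\E[z^\top S'z/|z|^4;\cG]$. Here $S'$ is the matrix $S$ formed from $C^{(1)}$, and $z\in\R^{k+1}$ is the projection of $C_1$. The integrand is bounded in $L^2$, by \eqref{eq:dist} and \eqref{eq:iso-moment}. Lindeberg's theorem lets us replace $z$ by an independent Gaussian vector. The result is $\E\Tr S'/(k^2-1)+o(1)$, and $\E\Tr S'$ is at most $2k$ for large $k$ and $n$ by Theorem~\ref{thm:iso}.
\end{proof}

\section{A local transfer at exponentially small scales}\label{sec:transfer}

Fix $k\ge4q+4$ and put $p=2kl$. Define
\[
\cW=\cW(C)=1+\|S\|^{q+1}+\frac1n\sum_{i=1}^n\bigl(|C^\dagger e_i|^{2q+2}+(nP_{ii})^p\bigr).
\]
By \eqref{eq:iso-moment} and Lemma~\ref{lem:moments},
\begin{equation}\label{eq:W}
\E[\cW^2;\cG]\le K.
\end{equation}
Let $\cL$ be the event that all entries of $X$ are at most $\sqrt n$ in absolute value. Then $\Prob(\cL^c)\le ln\Prob(|\xi|>\sqrt n)\to0$. For $C\in\cG$, $e^{-c_2n}\le\eps\le1$ and $z\in\R^{k\times l}$, define a measure $\nu_z$ on positive semidefinite matrices by
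\[
\nu_z(f)=\E\bigl[f(\Gamma)\phi_\eps(z-Z);\cL\mid C\bigr].
\]
Thus $\nu_z(d\Gamma)\,dz$ is the law of $(\Gamma,Z+\eps N)$ on $\cL$, where $N$ is an independent standard Gaussian matrix.

\begin{lemma}[Smoothed densities]\label{lem:density}\leavevmode
\begin{enumerate}
\item[(a)] $\nu_z\bigl((1+\|\Gamma\|^{1/2})^{q+1}\bigr)\le K\cW(1+|z|)^{-p}$.
\item[(b)] Take deterministic $C=C_n\in\cG$ with $\cW$ bounded, and suppose $\eps\to0$, $z_n\to z$ and $\Gamma^G\Rightarrow\Gamma_\infty$. Then $\nu_{z_n}$ converges weakly to $\phi(z)$ times the law of $\Gamma_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Decoupling}
For a set $J$ of positions, let $X_J$ be $X$ with all other entries set to zero. Suppose $f\ge0$ satisfies $f(X)\le K(f(X_J)+f(X_{J^c}))$ for all $J$. We claim that
\begin{equation}\label{eq:decouple}
\E f(X)\phi_\eps(z-Z)\le K\max_J\E f(X_J).
\end{equation}
By independence and Fourier inversion,
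\[
\E f(X_J)\phi_\eps(z-Z)\le\E f(X_J)\int e^{-\eps^2|\theta|^2/2}\prod_{i\notin J}|\varphi((V\theta)_i)|\,d\theta .
\]
For a uniformly random $J$, the product has mean $\prod_i\frac12(1+|\varphi((V\theta)_i)|)\le e^{-\cD(V\theta)/4}$. The same holds for $J^c$, so \eqref{eq:fourier} proves the claim.

\step{Proof of (a)}
Let $\hat X$ be $X$ with its entries of absolute value above $\sqrt n$ set to zero. Its entries have mean at most $n^{-1/2}$ in absolute value, and $r$th absolute moment at most $n^{r/2-1}$ for $r\ge2$. Rosenthal's inequality and Jensen's inequality give, for every deterministic $T$,
\[
\E|T\hat X_J|^r\le K\Bigl(|T|^r+n^{r/2-1}\sum_i|Te_i|^r\Bigr)\le\frac Kn\sum_i(\sqrt n\,|Te_i|)^r.
\]
Also $(1+|z|)^p\phi_\eps(z-Z)\le K(1+|Z|)^p\phi_{2\eps}(z-Z)$. Part (a) now follows from \eqref{eq:decouple}, at scale $2\eps$, with
\[
f(X)=(1+|V^\top\hat X|)^{2p}+(1+n^{-1/2}|C^\dagger\hat X|)^{2q+2}.
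\]

\step{Proof of (b)}
Applying \eqref{eq:decouple} to the indicator of $\cL^c$ shows that dropping the restriction to $\cL$ changes $\nu_{z_n}$ by mass $o(1)$. Fix $\Omega\succeq0$ of order $l$. Put $w=n^{-1/2}(C^\dagger)^\top\mathsf N\Omega^{1/2}$, where $\mathsf N$ is an independent $(n-k)\times l$ Gaussian matrix. Then
\[
e^{-\Tr(\Omega\Gamma)/2}=e^{-\Tr\Omega/(2n)}\,\E_{\mathsf N}e^{i\ip wX},\qquad V^\top w=0 .
\]
Since $\cW$ is bounded, $\max_iP_{ii}\to0$, $\max_i|C^\dagger e_i|=O(n^{1/4})$ and $|C^\dagger|^2=O(n)$. Hence $|w|$ is bounded in probability, and the largest entry of $w$ tends to zero in probability.

For a given $w$,
\[
\E e^{i\ip wX}\phi_\eps(z_n-Z)=(2\pi)^{-kl}\int e^{-i\ip\theta{z_n}-\eps^2|\theta|^2/2}\prod_i\varphi((V\theta+w)_i)\,d\theta .
\]
If $|w|$ is bounded and its largest entry tends to zero, the product equals $e^{-(|\theta|^2+|w|^2)/2}+o(1)$ uniformly for bounded $\theta$. Large $\theta$ are controlled by \eqref{eq:D} and \eqref{eq:fourier}. So the right side is $\phi(z)e^{-|w|^2/2}+o(1)$. For every $w$, the left side is bounded by \eqref{eq:decouple} with $f=1$. Averaging over $\mathsf N$ gives
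\[
\nu_{z_n}\bigl(e^{-\Tr(\Omega\Gamma)/2}\bigr)=\phi(z)\,\E e^{-\Tr(\Omega\Gamma^G)/2}+o(1).
\]
The Laplace transforms converge, and (a) gives tightness.
\end{proof}

For $k\le l$, let $Q$ be a Haar $q$-frame in $\R^l$, and define
\[
\psi(S,\Gamma)=\frac1{q!}\,\Psi_q(S)\,\E_Q\det(Q^\top\Gamma Q)^{1/2}.
\]
For $k>l$, exchange the roles of $(S,k)$ and $(\Gamma,l)$. Put $\lambda_{n,k}(B)=\E[\psi(S,\Gamma^G);\cG]$.

\begin{theorem}[Transfer]\label{thm:transfer}
For each $k\ge4q+4$ there is $c_k>0$ such that, for all sequences $M=M_n$ and $t=t_n\to0$ with $t_n\ge e^{-c_kn}$,
\[
t^{-q}F^\xi_M(t)=\lambda_{n,k}(B)+o(1).
\]
\end{theorem}

\begin{proof}
Choose $c_k$ so small that $\eps=t^2$ is allowed in Lemma~\ref{lem:density}, and that $\Prob(\cG^c)+e^{-n}=o(t^q)$, with room for constant multiples of $t$.

\step{Removing heavy columns and the residual}
Call a column heavy if it has an entry of absolute value above $\sqrt n$. This happens with probability $o(1)$. So for each fixed $\beta>0$, the proportion of heavy columns of $A$ exceeds $\beta$ with probability at most $e^{-n}$. The event $\{\rho\ge1/t\}$ is invariant under column permutations, and hence
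\[
\Prob(\rho\ge1/t,\ \cL^c)\le l\beta F^\xi_M(t)+le^{-n}.
\]
By Lemma~\ref{lem:moments} with exponent $2q$, we have $\Prob(\|C^\dagger B\|\ge t^{-3/4},\cG)=o(t^q)$. By Proposition~\ref{prop:block}, applied with thresholds $t/(1\pm t^{1/4})$, it suffices to prove
\begin{equation}\label{eq:goal}
t^{-q}\,\Prob\bigl(\varrho(S,Z,\Gamma)\ge1/t,\ \cG,\ \cL\bigr)=\lambda_{n,k}(B)+o(1).
\end{equation}

\step{Smoothing}
Let $\varrho^+(S,z,\Gamma)$ and $\varrho^-(S,z,\Gamma)$ be the supremum and infimum of $\varrho(S,z',\Gamma)$ over $|z'-z|\le t^{3/2}$. Since $\Prob(|\eps N|>t^{3/2})=o(t^q)$, the left side of \eqref{eq:goal} lies between $\E[I^-;\cG]-o(1)$ and $\E[I^+;\cG]+o(1)$, where
\[
I^\pm=t^{-q}\int\nu_z\{\Gamma:\varrho^\pm(S,z,\Gamma)\ge1/t\}\,dz .
\]
We treat $k\le l$. The case $k>l$ is the same after transposition, with Lemma~\ref{lem:cont} applied to the limit of $S$.

Write $z=\sum_{i\le k}\sigma_iu_iw_i^\top$, where $\sigma_1\le\dots\le\sigma_k$ and $(u_i)_{i\le k}$, $(w_i)_{i\le l}$ are orthonormal bases. Lebesgue measure is a constant multiple of $\prod_i\sigma_i^{q-1}\prod_{i<j}(\sigma_j^2-\sigma_i^2)\,d\sigma$ times Haar measure on the two bases. Substitute $\sigma_1=ts$. This cancels $t^{-q}$ and leaves a Jacobian bounded by $Ks^{q-1}|z|^{(k-1)l}$.

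\step{Domination}
The inequality $\varrho^+\ge1/t$ forces $s\le1+\|S\|^{1/2}\|\Gamma\|^{1/2}$. By Lemma~\ref{lem:density}(a) and Markov's inequality,
\[
\nu_z\{\varrho^\pm\ge1/t\}\le K\cW^{3/2}(1+s)^{-q-1}(1+|z|)^{-p}.
\]
After multiplication by the Jacobian, this is bounded by $\cW^{3/2}$ times a fixed integrable function of $(s,\sigma_2,\dots,\sigma_k)$. In particular $I^\pm\le K\cW^{3/2}$. Also $\E[\psi(S,\Gamma^G)\mid C]\le K\cW$. By \eqref{eq:W}, it remains to show that
\[
I^\pm-\E[\psi(S,\Gamma^G)\mid C]\longrightarrow0
\]
along every deterministic sequence $C_n\in\cG$ with $\cW$ bounded. Passing to a subsequence, assume $S\to S_\infty$ and $\Gamma^G\Rightarrow\Gamma_\infty$.

\step{The limit}
Fix $s>0$, positive $\sigma_2,\dots,\sigma_k$, and the two bases. Then $z\to z_0=\sum_{i\ge2}\sigma_iu_iw_i^\top$. Uniformly over $|z'-z|\le t^{3/2}$,
\[
t\,z'^\dagger\to s^{-1}w_1u_1^\top,\qquad \ker z'\to E=\operatorname{span}(w_{k+1},\dots,w_l).
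\]
Put $r^2=(u_1^\top S_\infty u_1)(\Gamma_\infty)_E[w_1]$. By \eqref{eq:varrho}, Lemmas~\ref{lem:cont} and~\ref{lem:density}(b), and Fubini's theorem,
\[
\nu_z\{\varrho^\pm\ge1/t\}\longrightarrow\phi(z_0)\Prob(r\ge s)
\]
for almost every choice of the parameters. The value $\phi(z_0)$ depends only on $\sigma_2,\dots,\sigma_k$. Dominated convergence gives $I^\pm\to\gamma\,\E r^q$, where the bases are now Haar distributed and $\gamma$ depends only on $k$ and $q$.

The matrix $Q=[w_1,w_{k+1},\dots,w_l]$ is a Haar $q$-frame. If $Q^\top\Gamma Q$ is invertible, then $\Gamma_E[w_1]=1/((Q^\top\Gamma Q)^{-1})_{11}$. Averaging its power $q/2$ over rotations of the frame gives $\det(Q^\top\Gamma Q)^{1/2}$, by the polar formula for the volume of an ellipsoid. If $Q^\top\Gamma Q$ is singular, both this average and the determinant vanish. Thus
\[
\E r^q=\E(u_1^\top S_\infty u_1)^{q/2}\,\E\det(Q^\top\Gamma_\infty Q)^{1/2}.
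\]

To find $\gamma$, make the same computation for Gaussian $Z$, with $S=e_1e_1^\top$ and $\Gamma=I$. Then $1/\varrho$ is the distance from the first row to the span of the others, so it has law $\chi_q$. The duplication formula gives $\Prob(\chi_q\le t)\sim t^q\,\E|g_1|^q/q!$. Hence $\gamma=\E|g|^q/q!$ with $g\in\R^k$, and $\gamma\,\E r^q=\E\psi(S_\infty,\Gamma_\infty)$. This is also the limit of $\E[\psi(S,\Gamma^G)\mid C]$, because $\psi$ is continuous and all moments of $\Gamma^G$ are bounded.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{The coefficient}
Given $C$, the matrix $\Gamma^G$ is distributed as $(I+\mathsf N^\top\Lambda\mathsf N)/n$ with $\mathsf N$ standard Gaussian. Its law is orthogonally invariant.

\begin{proof}[Proof of Theorem~\ref{thm:coeff}]
Let $k_0=4q+4$, and fix any $k\ge k_0$. Theorem~\ref{thm:transfer} at $t=1/n$ gives $\lambda_{n,k_0}(B)=\lambda_{n,k}(B)+o(1)$, uniformly in $B$. So the theorem holds with $c=c_{k_0}$, provided that $\lambda_{n,k}(B)-\Theta(H)/q!$ tends to zero uniformly in $B$ as $n\to\infty$ and then $k\to\infty$.

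By Lemma~\ref{lem:large}, the leading $q\times q$ block of $k\Gamma^G$ differs negligibly from $I_q$. Orthogonal invariance then shows that
\[
k^{q/2}\,\E[\det(Q^\top\Gamma^GQ)^{1/2}\mid C]-1
\qquad\text{and}\qquad
\E[\Psi_q(\Gamma^G)\mid C]-1
\]
are negligible.

The matrices $S/k$ and $B^\top B+\Delta$ have the same nonzero eigenvalues, as do $H$ and $B^\top B$. Each entry of $\mathsf G^\top\Delta\mathsf G$ has conditional $L^p$ norm at most $K_p(|\Tr\Delta|+|\Delta|)$, while the entries of $\mathsf G^\top B^\top B\mathsf G$ have bounded moments. Therefore $\Psi_q(S/k)-\Psi_q(H)$ and $\Phi_q(S/k)-\Phi_q(H)$ are negligible. Finally, $\Psi_q(S)=k^{q/2}\Psi_q(S/k)$, and polar decomposition gives
\[
\E_Q\det(Q^\top SQ)^{1/2}=\Phi_q(S)/\Phi_q(I_k)=(1+O(1/k))\,\Phi_q(S/k).
\]
Insert these estimates into the definition of $\psi$.
\end{proof}

\subsection{Ordinary thresholds}
For the rest of this section, $d\ge0$.

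\begin{proposition}[Weak comparison]\label{prop:weak}
Uniformly in $M$, the bounded Lipschitz distance between the laws of $\rho$ for $A$ and for $G$ tends to zero.
\end{proposition}

\begin{proof}
Write $o_\Prob(1)$ for a quantity that tends to zero in probability, uniformly in $B$, as $n\to\infty$ and then $k\to\infty$. Proposition~\ref{prop:block} and Lemma~\ref{lem:large} give $\rho=\varrho(S,Z,\Gamma)+o_\Prob(1)$.

\step{Gaussian replacement}
Fix $k$, and take a sequence $C_n\in\cG$ with $\cW$ bounded, $S\to S_\infty$ and $\Gamma^G\Rightarrow\Gamma_\infty$. Integrating Lemma~\ref{lem:density}(b) in $z$, with $\eps=1/n$, shows that $(Z,\Gamma)$ and $(Z^G,\Gamma^G)$ have the same limit in law. The two components of this limit are independent, so $\varrho$ is almost surely continuous there by Lemma~\ref{lem:cont}. In view of \eqref{eq:W}, we may replace $\varrho(S,Z,\Gamma)$ by $\varrho(S,Z^G,\Gamma^G)$.

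\step{Eliminating $\Gamma^G$}
Let $\Sigma$ be the diagonal matrix of singular values of $Z^G$. Let $U$ be its Haar matrix of left singular vectors, which is independent of $\Sigma$. The variable $\Tr\Sigma^{-2}/k$ is bounded in probability. Indeed, by interlacing, $\Tr\Sigma^{-2}$ is at most $2\smin(Z^G)^{-2}$ plus the trace of the inverse Gram matrix of $k-2$ rows. That trace has mean $(k-2)/q$, and $\Prob(\smin(Z^G)\le x/\sqrt k)\le x$ by \cite{Ede} and monotonicity in the number of columns.

Put $T=k^{-1/2}(Z^G)^\dagger S^{1/2}$. Since $\E[|T|^2\mid C,\Sigma]=k^{-2}\Tr\Sigma^{-2}\Tr S$, the norm $|T|$ is bounded in probability. Let $W_0$ be an orthonormal basis of $\ker Z^G$, and put $\mathsf T=[T\ W_0]$. Given $C$, this matrix is independent of $\Gamma^G$, so
\[
\E\bigl[|\mathsf T^\top(k\Gamma^G-I)\mathsf T|^2\mid C,\mathsf T\bigr]
\le K|\mathsf T|^4\Bigl(\Bigl(\frac kn(1+\Tr\Lambda)-1\Bigr)^2+\frac{k^2}{n^2}|\Lambda|^2\Bigr),
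\]
with $K$ absolute. By Lemma~\ref{lem:large}, $\mathsf T^\top k\Gamma^G\mathsf T=\operatorname{diag}(T^\top T,I_{q-1})+o_\Prob(1)$ in Hilbert--Schmidt norm. By \eqref{eq:varrho}, $\varrho^2$ is the largest eigenvalue of the Schur complement of the lower block of this matrix. Hence
\begin{equation}\label{eq:reduced}
\varrho(S,Z^G,\Gamma^G)^2=\lambda_{\max}\bigl(\Sigma^{-1}U^\top(S/k)U\Sigma^{-1}\bigr)+o_\Prob(1).
\end{equation}

\step{Comparing the spectra}
The law of the main term in \eqref{eq:reduced} depends on $S$ only through its spectrum. So take $S$ diagonal with decreasing entries, let $S'$ be its counterpart for the Gaussian ensemble, and use the same $U$ and $\Sigma$ for both. Put $\Delta'=(S-S')/k$. Comparing both spectra with that of $B^\top B$, Lemma~\ref{lem:large} and the Hoffman--Wielandt inequality give $|\Tr\Delta'|+|\Delta'|=o_\Prob(1)$. Each entry of $U^\top\Delta'U$ has second moment at most $Kk^{-2}((\Tr\Delta')^2+|\Delta'|^2)$ with respect to $U$. Therefore
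\[
\E_U|\Sigma^{-1}U^\top\Delta'U\Sigma^{-1}|^2\le K\bigl(\Tr\Sigma^{-2}/k\bigr)^2\bigl((\Tr\Delta')^2+|\Delta'|^2\bigr)=o_\Prob(1).
\]
Thus the main terms for the two ensembles differ by $o_\Prob(1)$.
\end{proof}

\begin{lemma}[Gaussian regularity]\label{lem:gauss}
Uniformly in $n$ and $M$, the functions $F^G_M$ are equicontinuous on compact subsets of $(0,\infty)$, and they tend to one as $t\to\infty$.
\end{lemma}

\begin{proof}
The matrix $W=GG^\top$ has density proportional to $(\det W)^{(d-1)/2}e^{-\Tr W/2}$. We translate it by $t^2H$, as is done for $d=1$ in \cite{Hag}, and obtain
\[
1-F^G_M(t)=\Prob(W\succ t^2H)=e^{-t^2/2}\,\E\det(I+t^2W^{-1}H)^{(d-1)/2}.
\]
For $d\ge1$ the expectation is nondecreasing in $t$, so $F^G_M(t')-F^G_M(t)\le(t'^2-t^2)/2$ for $t'\ge t$. For $d=0$ it is a convex decreasing function of $t^2$ with values in $[0,1]$, so its derivative in $t^2$ is at most $t^{-2}$ in absolute value. This proves equicontinuity.

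Next, $\rho=\|G^\dagger B\|\ge|B^\top u|/\smin(G)$, where $u$ is the least left singular vector, which is uniform on the sphere. The variable $\sqrt n\,\smin(G)$ is bounded in probability \cite{Sza}. Also $\Prob(g^\top Hg\le x)\le e^{1/2}\E e^{-g^\top Hg/(2x)}\le\sqrt{ex}$. Hence $1/\rho$ is bounded in probability, uniformly in $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ be the smaller of the constants of Theorem~\ref{thm:coeff} for the two entry laws. It suffices to consider sequences $M_n$ and $t_n\ge e^{-cn}$ with $t_n\to t\in[0,\infty]$.

If $t=0$, apply Theorem~\ref{thm:coeff} to both laws and use $\Psi_q\ge(2/\pi)^{q/2}$.

If $0<t<\infty$, Proposition~\ref{prop:weak} and Lemma~\ref{lem:gauss} give $F^\xi_{M_n}(t_n)-F^G_{M_n}(t_n)\to0$. Moreover, $F^G_{M_n}(t_n)$ stays bounded below. Otherwise, along a subsequence, monotonicity would contradict Theorem~\ref{thm:coeff} at thresholds tending to zero slowly enough.

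If $t=\infty$, the previous case, monotonicity and Lemma~\ref{lem:gauss} show that both probabilities tend to one.
\end{proof}

\section{Applications}\label{sec:applications}

Assume \eqref{eq:entry} and $d\ge0$. The following extend the corresponding applications in \cite{Hag}.

\begin{corollary}[Sample covariance matrices]
For any deterministic $\Sigma\succ0$, the ratio of
\[
\Prob\bigl(\lambda_{\min}(\Sigma^{1/2}AA^\top\Sigma^{1/2})\le t^2/\Tr\Sigma^{-1}\bigr)
\]
to its Gaussian counterpart tends to one, uniformly in $\Sigma$ and in $t\ge e^{-cn}$.
\end{corollary}

\begin{proof}
Take $M=\Sigma^{1/2}$ in Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}[One right-hand side]
Let $x$ be the shortest solution of $Ax=b$, and set $|x|=\infty$ if $A$ is rank deficient. Uniformly over deterministic unit vectors $b$ and $t\ge e^{-cn}$,
\[
\Prob(|x|\ge1/t)=(1+o(1))\,\Prob(\chi_q\le t).
\]
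\end{corollary}

\begin{proof}
For fixed $n$, let $H\to bb^\top$ in Theorem~\ref{thm:main}. Then $\rho\to|x|$. The uniform bound passes to the limit at continuity points, and then to all $t$ by right continuity. In the Gaussian case, $1/|x|$ has law $\chi_q$ by rotational invariance.
\end{proof}

\section{Scope of the method}\label{sec:scope}

Three questions are not answered here. First, we do not determine the best exponent $c$. For random signs and $M=I$, the upper bound in \cite{Gong} suggests that it is governed by the singularity probability. Second, our errors are qualitative, since Lemma~\ref{lem:sum} rests on dominated convergence. Third, for tall matrices we treat only thresholds tending to zero, with error $o(t^q)$. This is a relative asymptotic when $\Phi_q(H)$ is bounded below, and an upper bound when $\Phi_q(H)\to0$. We have not proved a relative comparison for tall matrices in that degenerate regime.

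\appendix
\section{Arithmetic structure of the normal space}\label{app:lcd}

We prove Proposition~\ref{prop:lcd} by the least common denominator method of Rudelson and Vershynin \cite{RV08,RV09}, with the weighted random rounding of Livshyts \cite{Liv,LTV}. The argument is standard and is included to give the exact form used above.

\begin{proof}[Proof of Proposition~\ref{prop:lcd}]
Full rank follows from (I1). For a small $\alpha\in(0,1)$ and a unit vector $x$, put
\[
\LCD(x)=\inf\{s>0:\dist(sx,\Z^n)<\min(\rho_0s/2,\alpha\sqrt n)\}.
\]
Choose $0<a<b$ with $\Prob(a\le|\bar\xi|/2\pi\le b)>0$. Since $\cD(\theta)\ge8\,\E\dist(\bar\xi\theta/2\pi,\Z^n)^2$, we have
\begin{equation}\label{eq:lcd-D}
\cD(sx)\ge c\min(s^2,\alpha^2n),\qquad |s|<\LCD(x)/b,
\end{equation}
with $c$ independent of $\alpha$. It therefore suffices to show that, with the required probability, all unit vectors in $\ker C^\top$ have exponentially large $\LCD$.

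\step{Small denominators}
An integer vector $z$ has at most $|z|^2$ nonzero entries. So $\LCD(x)<\sqrt{\delta_0n}/2$ forces $x$ to be compressible. Suppose $\ker C^\top$ contains a compressible vector $x$, and append $k$ independent columns to $C$. By Markov's inequality, the transpose of the resulting square matrix maps $x$ to a vector of norm at most $c\sqrt n$ with conditional probability at least $1/2$. By (I2), such an $x$ exists with probability at most $4e^{-cn}$.

\step{Rounding}
Let $R_i$ be the rows of $C$, and let $m_i$ be the least nonnegative integer with $|R_i|\le2^{m_i}\sqrt n$. Then $\E2^{m_i}\le3$. Hence $\sum_im_i\le2n$ outside an event of probability $(3/4)^n$, and there are at most $8^n$ such vectors $(m_i)$.

Fix $D\ge\sqrt{\delta_0n}/2$. Let $\mathcal T$ be the deterministic set of vectors $\theta=sx$ with $|x|=1$, $\LCD(x)\ge D$, $D\le s<2D$ and $\dist(\theta,\Z^n)\le\alpha\sqrt n$. If a unit vector in $\ker C^\top$ has $\LCD$ in $[D,2D)$, then $\ker C^\top$ contains some $\theta\in\mathcal T$. Round its coordinates independently and without bias to the lattice $\prod_i\alpha2^{-m_i}\Z$. The rounded vector $y$ satisfies $\E|C^\top y|^2\le\alpha^2n^2$. So some lattice point $y$ satisfies
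\[
|y-\theta|\le\alpha\sqrt n,\qquad|C^\top y|\le\alpha n .
\]
There are at most $(KD/\sqrt n)^n$ integer points within $\alpha\sqrt n$ of $\mathcal T$. By a volume comparison, each lattice has at most $K^n$ points within $2\alpha\sqrt n$ of any one of them. Thus $y$ belongs to a deterministic set of size $(KD/\sqrt n)^n$, with $K$ independent of $\alpha$.

\step{The union bound}
Fix such a $y$, a point $\theta\in\mathcal T$ within $\alpha\sqrt n$ of it, and $u\ge\alpha\sqrt n$. For $|s|\le1/u$ we have $|s(y-\theta)|\le1$ and $|s\theta|<D/b$. Esseen's inequality, \eqref{eq:D} and \eqref{eq:lcd-D} give
\[
\Prob(|\ip y{C_1}|\le u)\le Ku\int_{-1/u}^{1/u}e^{-c\min(s^2D^2,\alpha^2n)}\,ds\le\frac{Ku}D,
\]
provided $D\le e^{c\alpha^2n}$. By (I3), $\Prob(|C^\top y|\le\alpha n)\le(K\alpha\sqrt n/D)^{n-k}$. Summing over $y$ gives at most $K^n\alpha^{n-k}(D/\sqrt n)^k$. This is less than $e^{-n}$ once $\alpha$ is small enough in terms of $k$ and the entry law. A union bound over the $O(n)$ dyadic values of $D$ completes the proof.
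\end{proof}

\end{document}
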